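\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\LL{\mathbb L}
\def\Ric{\mathrm{Ric}}\def\Alb{\mathrm{Alb}}\def\Mon{\mathrm{Mon}}
\def\reg{\mathrm{reg}}\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\rat{\dashrightarrow}

\title{Fundamental groups of projective manifolds with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a compact complex manifold of dimension $n$, with a K\"ahler metric $\omega$ such that
\begin{equation}\label{hyp}
\Ric(\omega)\ge-\omega,\qquad \mathrm{diam}(X,\omega)\le D.
\end{equation}
If the volume is also bounded below, Anderson's theorem \cite{An} leaves only finitely many possibilities for $\pi_1(X)$. For Riemannian metrics the volume bound cannot be dropped, as lens spaces and nilmanifolds show. Without it, Kapovitch and Wilking \cite{KW} proved finiteness modulo a nilpotent normal subgroup, whose torsion and extension class remain uncontrolled. K\"ahler metrics can collapse too, and we ask whether their collapse can produce infinitely many groups. We treat projective $X$, with no assumption on the class of $\omega$.

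\begin{theo}\label{thm1}
For each $n$ and $D$ there is a finite list of groups with the following property. If a projective $n$-fold $X$ has a K\"ahler metric satisfying \eqref{hyp}, then $\pi_1(X)/N$ is in the list, for a normal subgroup $N$ which is contained in every subgroup of finite index.
\end{theo}

So only finitely many algebraic fundamental groups occur, and only finitely many residually finite fundamental groups. In particular the torsion of $H_1(X,\Z)$ has bounded order, and so does $\pi_1(X)$ when it is finite. When the diameter is small we obtain more.

\begin{theo}\label{thm2}
There is $\epsilon(n)>0$ such that, for projective $n$-folds satisfying \eqref{hyp} with $D=\epsilon(n)$, the group $\pi_1(X)$ is virtually abelian and has finitely many possibilities. If such an $X$ is not uniruled, then $c_1(X)=0$ in real cohomology.
\end{theo}

We do not treat non-projective manifolds, and we do not prove that $N$ is always trivial: see Remark \ref{last}.

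The metric enters through one integrability estimate. To prove it we smooth a singular weight and solve a Monge-Amp\`ere equation whose solutions have Ricci curvature bounded below, a device used for cone metrics in \cite{CDS}. The estimate bounds the base of an Iitaka fibration, and the rest of the work concerns the fibres. Prokhorov and Shramov \cite{PS} bounded the finite groups acting on a fixed non-uniruled variety of irregularity zero, but we need a bound depending only on the dimension. The quotient $(X\times X)/G$ that we use for this, and the idea of estimating a determinant along its diagonal, come from the proof of the index conjecture in \cite{UI}. There the determinant is built from Frobenius, while ours is a Wronskian.

We rely on four theorems from preprints of 2026.
\begin{enumerate}
\item[(A)] \cite[Theorem 11.1]{LA} A smooth projective variety with pseudoeffective canonical class has a good minimal model.
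\item[(B)] \cite[Theorem 1.1]{UI} There is $m=m(d)$ such that $|mK_Y|$ is nonempty and defines the Iitaka fibration for every smooth projective $Y$ with $\dim Y\le d$ and $\kappa(Y)\ge0$.
\item[(C)] \cite[Theorem 1.2]{UI} Projective log canonical pairs $(Y,\Delta)$ of fixed dimension, with $K_Y+\Delta\sim_\Q0$ and coefficients in a fixed rational DCC set, satisfy $r(K_Y+\Delta)\sim0$ for a fixed $r$.
\item[(D)] \cite[Theorem 1.1]{LY} The order of a torsion point of an abelian variety over $\C(t)$ with trivial trace is bounded in terms of its dimension.
\end{enumerate}

Throughout, ``bounded'' means bounded in terms of $n$ and $D$, and $c,C$ are positive constants depending only on these. A \emph{fibration} is a dominant rational map with irreducible general fibre. We often use two facts about groups. Finite subgroups of $GL_r(\Z)$ inject into $GL_r(\Z/3)$. A finitely presented group has finitely many subgroups of a given index, and finitely many extensions with a given finite kernel.

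\section{Proof of Theorem \ref{thm1}}

Let $f:X\rat Z$ be the maximal rationally connected fibration, with $Z$ smooth and projective. Then $\Gamma=\pi_1(X)$ equals $\pi_1(Z)$ \cite{Ko1}, and we may assume $\dim Z>0$. The class $K_Z$ is pseudoeffective \cite{GHS,BDPP}, so $Z$ has a terminal good minimal model $W$. After blowing up, $Z\to W$ is a morphism. Let $g:W\to B$ be the Iitaka fibration and write $K_W\sim_\Q g^*P$ with $P$ ample. Put $b=\dim B$. A general fibre $F$ of $Z\to B$ has Kodaira dimension zero. There are four tasks:
\begin{enumerate}
\item bound the singularities of pluricanonical divisors on $W$;
\item bound $B$, and the quotient of $\Gamma$ by the image of $\pi_1(F)$;
\item bound the residually finite quotient of $\pi_1(F)$;
\item control the way in which these two groups fit together.
\end{enumerate}
We begin with the first.

\begin{prop}\label{skoda}
There is $a=a(n,D)>0$ such that, under \eqref{hyp}, $e^{-au}$ is integrable for every $\omega$-plurisubharmonic function $u$.
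\end{prop}

\begin{proof}
Let $\mu$ be the normalized volume of $\omega$. By decreasing approximation \cite{BK}, it suffices to prove $\int e^{-au}d\mu\le C$ for smooth $u$ with $\sup u=0$. For $s\in[0,1]$ the Aubin-Yau theorem gives a smooth path of metrics $\omega_s=2\omega+\ddb\varphi_s$ whose normalized volumes are
\[
\mu_s=e^{h}\mu,\qquad h=\varphi_s-su.
\]
We have $\Ric(\omega_s)\ge-\omega-(\omega_s-2\omega)-s\omega\ge-\omega_s$.

Suppose that $\mathrm{diam}(\omega_s)\le2D+4$. The lower bound for the Green function \cite{BM} gives $\sup v\le\int v\,d\mu_s+C$ for every $\omega_s$-plurisubharmonic $v$, and likewise for $\omega$. Put $I=\int\varphi_s\,d(\mu-\mu_s)\ge0$. Taking $v=u-\varphi_s/2$ we find $\int u\,d(\mu-\mu_s)\le I/2+C$. Hence
\[
\int h\,d\mu_s-\int h\,d\mu=-I+s\int u\,d(\mu-\mu_s)\le-I/2+Cs.
\]
The two terms $\int h\,d\mu_s$ and $-\int h\,d\mu$ are relative entropies, so they are nonnegative. Both of them, and $I$, are therefore at most $Cs$. By Pinsker's inequality $\|\mu_s-\mu\|\le C\sqrt s$. If $\lambda_i$ are the eigenvalues of $\omega_s$ relative to $2\omega$, then $\int\sum\lambda_i\,d\mu=n$, and so
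\[
\int\sum(\lambda_i-1-\log\lambda_i)\,d\mu=-\int h\,d\mu\le Cs.
\]
It follows that $\omega_s\le(4+\Psi)\omega$, where $\Psi\ge0$ and $\int\Psi\,d\mu\le Cs$.

Any two unit balls of $\omega_s$ have $\mu_s$-measure at least $c$, by volume comparison. For small $s$ they have $\mu$-measure at least $c/2$. The segment inequality \cite{CC} gives a minimal $\omega$-geodesic between them along which $\int\Psi\le Cs$. Thus $\mathrm{diam}(\omega_s)\le2D+3$ if $s\le a(n,D)$. By continuity from $s=0$, all these estimates hold on $[0,a]$.

Finally $\int\varphi_a\,d\mu_a\ge a\int u\,d\mu_a\ge-C$. Taking $v=-\varphi_a$ gives $\varphi_a\ge-C$, so $\int e^{-au}d\mu=\int e^{-\varphi_a}d\mu_a\le C$.
\end{proof}

\begin{prop}\label{klt}
The pair $(W,a\Theta)$ is klt for every effective $\Theta\sim_\Q K_W$.
\end{prop}

\begin{proof}
Let $\nu$ be the measure on $W$ defined by a smooth metric on $K_W$ with curvature $\theta\ge0$. The general fibres $X_z$ of $f$ are compact, of dimension $r$ say. Define $\varphi$ on each of them by
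\[
(\omega+\ddb\varphi)^r|_{X_z}=e^{\varphi}\,\omega^n/f^*\nu.
\]
These are the K\"ahler-Einstein metrics twisted by the form $\omega+\Ric(\omega)\ge0$. P\u aun \cite[Theorem 1.1 and its proof]{Pa} shows that, on a resolution of $f$, their volume forms define a singular metric on the relative canonical bundle whose curvature is positive after adding the twisting form. The pull-back of $\nu$ to $Z$ has bounded density. Hence $\omega+\ddb\varphi\ge f^*\theta$ on a Zariski open set, and $\varphi$ is locally bounded above outside a subset of $X$ of codimension two. So $\varphi$ extends to an $\omega$-plurisubharmonic function on $X$, and is bounded above. Integration over the fibres shows that $\nu$ is at most a constant times $f_*\omega^n$.

Let $\psi$ be a $\theta$-plurisubharmonic potential for $\Theta$. Then $u=\varphi+f^*\psi$ is $\omega$-plurisubharmonic. Proposition \ref{skoda} gives $\int_We^{-a\psi}d\nu<\infty$.
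\end{proof}

For the second task assume $b>0$. The canonical bundle formula \cite{Am} gives $P\sim_\Q K_B+\Delta+M$, where $\Delta\ge0$ and $M$ is the trace of a nef b-divisor. It also gives a klt boundary $\Delta'$ with $K_B+\Delta'\sim_\Q P$. For a prime divisor $V\subset B$, let $m_V$ be the greatest common divisor of the multiplicities of the divisors of $Z$ dominating $V$. Put $\Delta_0=\sum(1-1/m_V)V$, so that $\Delta_0\le\Delta$.

\begin{prop}\label{base}
\begin{enumerate}
\item[(i)] A prime divisor of $W$ dominating a prime divisor $V\subset B$ has bounded multiplicity in $g^*V$.
\item[(ii)] A small loop around any divisor over $B$ has bounded order in the orbifold group $\pi_1(B_\reg,\Delta_0)$.
\item[(iii)] A bounded multiple $H$ of $P$ is very ample, and $H^b$, $\Delta\cdot H^{b-1}$, $M\cdot H^{b-1}$ are bounded.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B^\sharp\to B$ be a small $\Q$-factorialization. For effective $\Theta\sim_\Q P$, Proposition \ref{klt} shows that the generalized pair $(B,\Delta+a\Theta+M)$ is klt. Hence
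\begin{equation}\label{bklt}
(B^\sharp,\Delta_0+a\Theta)\ \text{ is klt.}
\end{equation}
Making $\Theta$ singular at a smooth point gives $P^b\le(b/a)^b$. By (B), for a bounded $m$ the members of $|mK_W|$ are pull-backs of divisors $G\sim_\Q mP$, which define a birational map of $B$. Thus $P^b\ge m^{-b}$. If $H_0$ is the free moving part on a resolution, then $K+(b+1)H_0$ is pseudoeffective there. Pushing forward, we see that
\begin{equation}\label{psef}
CP-\Delta-M\ \text{ is pseudoeffective.}
\end{equation}

If the multiplicity $k$ in (i) is at least $2$, then $\Delta\ge V/2$. By \eqref{psef} there is an effective $\Theta\sim_\Q P$ with $\Theta\ge cV$, and Proposition \ref{klt} gives $ack<1$.

For a valuation $v$ centred at a point of $B^\sharp$, counting sections gives divisors $\Theta$ with $v(\Theta)$ at least $(P^b/\mathrm{vol}(v))^{1/b}$, up to an arbitrarily small error. So by \eqref{bklt} every normalized volume of $(B^\sharp,\Delta_0)$ is at least $a^bP^b$; this is the argument of \cite{BJ}. The local orbifold fundamental groups are finite \cite{Br}, and their orders are at most $b^b$ divided by the normalized volume \cite{XZ}. This proves (ii). It also bounds the Cartier index of every Weil divisor on $B^\sharp$.

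Since $g^*G$ is integral, (i) bounds the denominators of $G$. So a bounded multiple of $G$ is Cartier on $B^\sharp$. Effective base point freeness and very ampleness \cite{Ko2}, applied with the boundary $\Delta'$, give $H$. The remaining bounds follow from \eqref{psef}.
\end{proof}

Choose an aspherical Zariski open set $B^0\subset B_\reg$ over which $Z\to B$ is smooth, and let $Z^0$ be its preimage. The kernel of $\pi_1(Z^0)\to\Gamma$ is normally generated by small loops around the prime divisors in $Z\setminus Z^0$. We call such a loop \emph{ordinary} if its divisor dominates a divisor of $B$, and \emph{exceptional} otherwise. Killing $\pi_1(F)$ and the ordinary loops in $\pi_1(Z^0)$ gives $\pi_1(B_\reg,\Delta_0)$. Let $Q$ be the quotient of $\Gamma$ by the image of $\pi_1(F)$.

\begin{prop}\label{Q}
The pairs $(B,\mathrm{Supp}\,\Delta_0)$ form a bounded family. For each topological type of their log resolutions there are finitely many possibilities for $Q$, as a quotient of $\pi_1(B_\reg\setminus\Delta_0)$.
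\end{prop}

\begin{proof}
The first statement follows from Proposition \ref{base}(iii). Take log resolutions in a bounded family, unchanged over $B_\reg\setminus\Delta_0$, and let $\gamma_i$ be loops around the boundary components. Each loop killed in passing to $Q$ is conjugate to a monomial in the commuting loops $\gamma_i$ at one stratum. Each $\gamma_i$ has bounded order in $Q$ by Proposition \ref{base}(ii). So only finitely many sets of relations can occur.
\end{proof}

The third task rests on the following result, which we prove in Section \ref{sec3}.

\begin{theo}\label{groups}
Let $Y$ be a smooth projective $n$-fold with $\kappa(Y)=0$. A finite group of automorphisms of $Y$ which acts trivially on $\Alb(Y)$ has order bounded in terms of $n$.
\end{theo}

Let $\Phi$ be the quotient of $\pi_1(F)$ by the intersection of its subgroups of finite index.

\begin{prop}\label{fibre}
The group $\Phi$ has a characteristic subgroup $\Lambda$ of bounded index which is free abelian of rank at most $2n$.
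\end{prop}

\begin{proof}
Every finite \'etale cover of $F$ has irregularity at most $n$ \cite{Ka1}. Take a Galois cover $F'$ of maximal irregularity, and let $N_0$ be the kernel of $\pi_1(F')\to H_1(F',\Z)/\text{torsion}$. For any Galois cover $F''$ of $F$ dominating $F'$, the map $\Alb(F'')\to\Alb(F')$ is an isogeny, and $N_0$ acts trivially on $\Alb(F'')$. By Theorem \ref{groups}, the image of $N_0$ in $\mathrm{Gal}(F''/F)$ has bounded order. Hence so does its image in $\Phi$, and $\Phi$ is virtually abelian.

Let $\Phi'$ consist of the elements which centralize a subgroup of finite index. It has bounded index, and its torsion elements form a finite subgroup with free abelian quotient. We can take $F'$ to be the cover defined by $\Phi'$, so this finite subgroup has bounded order $k$. The $(2k\cdot k!)$-th powers in $\Phi'$ generate a suitable $\Lambda$.
\end{proof}

Let $N\subset\Gamma$ be the image of the kernel of $\pi_1(F)\to\Phi$, and put $\Gamma'=\Gamma/N$. The subgroup $N$ is normal and lies in every subgroup of finite index. We will show that $\Gamma'$ has finitely many possibilities. If $b=0$ then $\Gamma'=\Phi$, and this follows from Proposition \ref{fibre} and the Jordan-Zassenhaus theorem. So we again assume $b>0$, and turn to the fourth task.

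Let $\Pi$ be the quotient of $\pi_1(Z^0)$ by the kernel of $\pi_1(F)\to\Phi$, and let $\mathcal K$ be the kernel of $\Pi\to\Gamma'$. Conjugation makes $\Lambda$ a local system on $Z^0$. It is the lattice of an abelian scheme $\mathcal A$, whose fibres are the Albanese varieties of the covers of $F$ defined by $\Lambda$. Its monodromy group $\Mon\subset GL(\Lambda)$ therefore acts semisimply on $\Lambda_\Q$ \cite{De}. Let $\Pi_3\subset\Pi$ and $\Mon_3\subset\Mon$ be the kernels of the action on $\Lambda/3\Lambda$. The group $\Pi_3\cap\Phi$ acts trivially on $\Lambda$. So $\mathcal A$ defines an abelian scheme on the cover $B'\to B^0$ given by the image of $\Pi_3$, and this cover has bounded degree.

Let $S\subset B_\reg$ be a general complete intersection curve of $H$. It meets every component of $B\setminus B^0$ of codimension one. By the Lefschetz theorem its preimage $S'\subset B'$ has monodromy group $\Mon_3$. By the \emph{height} of an abelian scheme over a finite cover of $S$ we mean the degree of its semistable Hodge bundle, divided by the degree of the cover.

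The height of $\mathcal A$ is at most $M\cdot S$. Indeed, over the algebraic closure of $\C(S)$, the cover of the fibre of $W$ defined by $\Lambda$ has a quasi-\'etale cover $T\times T'$, with $T$ abelian and $q(T')=0$ \cite{HP}. So $\mathcal A$ is a quotient of $T$. The degree of the moduli part is nonnegative, additive for products, and unchanged by quasi-\'etale covers of the fibre \cite{Am}. For an abelian variety it is the height. This proves the claim.

By Zarhin's trick, $(\mathcal A\times\mathcal A^\vee)^4$ is principally polarized. It defines a map from $S'$ to the Satake compactification $\overline{\mathsf A}$ of a Siegel variety of level $3$. The Hodge bundle is ample on $\overline{\mathsf A}$, so this map has bounded degree.

\begin{prop}\label{torsion}
The coinvariants $\Lambda_{\mathcal K}$ have torsion of bounded order.
\end{prop}

\begin{proof}
Let $R$ be the image of $\Z[\Mon_3]$ in $\mathrm{End}(\Lambda\oplus\Lambda^*)$. The local monodromies $u$ of $S'$ are unipotent, because the level is $3$. If $S'\to\overline{\mathsf A}$ is constant then $\Mon_3$ is trivial. Otherwise its image lies in a bounded family of curves, and $S'$ has bounded degree over the image. In either case the order $R$ and the pairs $(R,u)$ have finitely many isomorphism types.

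Let $\mathcal O=\bigoplus R\gamma$, summed over the cosets $\gamma$ of $\Mon_3$ in $\Mon$, be the crossed product. It acts on $\Lambda$. If there are $d$ cosets, the trace form of $\mathcal O$ has discriminant $\pm(d^{\,\mathrm{rk}R}\,\mathrm{disc}\,R)^d$. So $e\mathcal M\subset\mathcal O\subset\mathcal M$ for a maximal order $\mathcal M$ and a bounded integer $e$. Let $J\subset\mathcal O$ be the ideal generated by the elements $k-1$ with $k\in\mathcal K$. Then $\Lambda_{\mathcal K}=\Lambda/J\Lambda$.

Let $z$ be a primitive central idempotent of $\mathcal O_\Q$ such that $\mathcal K$ acts nontrivially on $z\Lambda_\Q$. It suffices to show that $J$ contains a bounded nonzero multiple of $z$. We first find in $J$ a bounded multiple of an idempotent $\varepsilon$ with $z\varepsilon\ne0$.

Suppose that some $u$ acts nontrivially on $z\Lambda_\Q$. By Proposition \ref{base}(i), a bounded power of a conjugate of an ordinary loop acts as $u^j$, with $j\ge1$ bounded. So $u^j-1\in J$. The ideal of $R$ generated by $u^j-1$ contains a multiple of the idempotent which generates it over $\Q$. This multiple is bounded, because there are finitely many types of $(R,u^j)$.

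Suppose instead that every $u$ acts trivially on $z\Lambda_\Q$. Then the ordinary loops act there with finite order. If they all act trivially, the exceptional loops act with finite order, by Proposition \ref{base}(ii) and because $\Phi$ acts through a finite group. In either case some $k\in\mathcal K$ acts with finite order $j>1$, and $j$ is bounded. We take $\varepsilon=z(1-j^{-1}\sum_{i=1}^jk^i)$, for which $ej\varepsilon\in J$.

Thus $\ell z\varepsilon\in J$ for a bounded $\ell$. The two-sided ideal of $z\mathcal M$ generated by $\ell z\varepsilon$ contains $\ell z$. To see this, compare the orders of the two sides of $(\ell z\varepsilon)^i=\ell^{i}z\varepsilon$ at each prime of $z\mathcal M$, and let $i\to\infty$. Hence $e^2\ell z\in J$.
\end{proof}

We can now finish the proof. Put $\LL=\Lambda_{\mathcal K}/\text{torsion}$. This is a $\Gamma'$-module, and $\LL_\Q$ is a semisimple local system on all of $Z$. The projection $\Lambda\to\LL_\Q$ defines a class in $H^1(\Phi,\LL_\Q)=\mathrm{Hom}(\Lambda,\LL_\Q)^\Phi$. It gives a monodromy invariant class in $H^1(F,\LL_\Q)$. The decomposition theorem for semisimple local systems \cite{Sa} implies the global invariant cycle theorem, so this class extends to $H^1(Z,\LL_\Q)$. We obtain a cocycle on $\Gamma$ which vanishes on $N$ and restricts to the projection on $\Lambda$.

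Let $\bar\Lambda$ be the image of $\Lambda$ in $\Gamma'$, and put $Q_1=\Gamma'/\bar\Lambda$. The cocycle shows that $\Lambda_{\mathcal K}\to\LL$ factors through $\bar\Lambda$. So the torsion subgroup $\Lambda_0$ of $\bar\Lambda$ has bounded order by Proposition \ref{torsion}, and we have an extension
\begin{equation}\label{ext}
0\to\LL\to\Gamma'/\Lambda_0\to Q_1\to1 .
\end{equation}
The cocycle also shows that the class of \eqref{ext} in $H^2(Q_1,\LL)$ is torsion.

The group $Q_1$ is an extension of $Q$ by a group of bounded order. We claim that the pair $(Q_1,\LL)$ has finitely many possibilities. The kernel $Q_2$ of the action of $Q_1$ on $\LL/3\LL$ acts on $\LL$ through its image $Q_3\subset Q$. This subgroup defines a cover $S''\to S$ of bounded degree, branched only over $\Delta_0$. Now $\LL_\Q$ is a sum of isotypic components of $\Lambda_\Q$, so $\LL$ is the lattice of an isogeny factor of $\mathcal A$. As before we get a map of bounded degree from $S''$ to a Satake compactification. The pair $(B,\mathrm{Supp}\,\Delta_0)$, the cover $S''\to S$ and this map together vary in a bounded family. By Proposition \ref{Q}, the triple $(Q,Q_3,\LL_\Q)$ has finitely many possibilities. As a representation of $Q_1$, $\LL_\Q$ is semisimple and is contained in the representation induced from $Q_2$. The claim follows from the Jordan-Zassenhaus theorem.

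Since $Q_1$ is finitely presented, $H^2(Q_1,\LL)$ has finite torsion. So there are finitely many extensions \eqref{ext}, and finitely many groups $\Gamma'$. This proves Theorem \ref{thm1}, given Theorem \ref{groups}.

\section{Proof of Theorem \ref{groups}}\label{sec3}

In this section the notation is independent of Section 2, and constants depend only on the dimension. The main step is the following.

\begin{prop}\label{main}
Let $X$ be a terminal projective variety of dimension $n>0$ with $K_X\sim0$ and $q(X)=0$. Let $G$ be a finite abelian group of automorphisms preserving the volume form, and let $L$ be the pull-back of an ample divisor on $V=X/G$. Then $(X,G,L)$ determines an equivariant fibration $X\rat X_1$, with $\dim X_1>0$ and fibres of Kodaira dimension zero, such that $G$ acts on $X_1$ through a group of bounded order. The construction commutes with automorphisms of the ground field.
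\end{prop}

We may take $L$ very ample. Put $Z=(X\times X)/G$, with the diagonal action, and let $P$ be the pull-back of $L\boxplus L$ by $Z\to V\times V$. The volume forms descend, so $V$ and $Z$ are canonical with trivial canonical divisor. The \emph{width} $w(X,L)$ is the supremum of the multiplicities, at a very general point, of effective $\Q$-divisors $\Q$-linearly equivalent to $L$. We need four lemmas.

\begin{lem}\label{terminal}
$Z$ is terminal.
\end{lem}

\begin{proof}
Write $A$ for log discrepancy. Let $E$ be a divisor over $X\times X$, lying with ramification index $e$ above an exceptional divisor $E'$ over $Z$. Then $A(E)=eA(E')$. If $e=1$ we are done, since $X\times X$ is terminal. If $e>1$, the inertia group is nontrivial and acts faithfully on each factor. So $\mathrm{ord}_E$ restricts nontrivially to each factor, say to $c_i\,\mathrm{ord}_{E_i}$. On $\C(V)$ these valuations take values in $e\Z$. As $V$ is canonical, $c_iA(E_i)\ge e$. Hence $A(E)\ge c_1A(E_1)+c_2A(E_2)\ge2e$.
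\end{proof}

\begin{lem}\label{tensor}
Let $Y$ be a canonical projective $n$-fold with $K_Y\sim0$, and let $L$ be ample. Subsheaves of $\Omega^{\otimes p}$ on $Y_\reg$ have nonpositive $L$-degree. A nonzero section of $\Omega^{\otimes p}\otimes kL$ on $Y_\reg$ vanishes at a very general point $y$ to order at most $kw(Y,L)+np$.
\end{lem}

\begin{proof}
Let $Y'$ resolve the blow-up of $y$, with exceptional divisor $E$ over $y$. For a movable class $\gamma$, every quotient of $\Omega_{Y'}$ has nonnegative degree \cite{CP}. So $\mu_{\max}(\Omega_{Y'})\le K_{Y'}\cdot\gamma$, and $\mu_{\max}(\Omega_{Y'}^{\otimes p})\le pK_{Y'}\cdot\gamma$ by \cite{GKP}. Taking $\gamma=L^{n-1}$ gives the first statement. If a section vanishes to order $\tau$, then by \cite{BDPP} the class $kL-\tau E+pK_{Y'}$ is pseudoeffective after adding divisors over $\mathrm{Sing}\,Y$. Add a small multiple of $L$ and push forward. Since $K_{Y'}=(n-1)E$ near $E$, the second statement follows.
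\end{proof}

\begin{lem}\label{wronskian}
$w(Z,P)\ge c\,w(X,L)$.
\end{lem}

\begin{proof}
Put $\rho=w(X,L)$ and $w=w(Z,P)$. All $k$ below are large and divisible.

We first find a divisor with large multiplicity along the diagonal. Filter $H^0(kL)\otimes\mathcal O_{X_\reg}$ by order of vanishing. The graded pieces are subsheaves $\mathcal Q_j\subset\mathrm{Sym}^j\Omega\otimes kL$, of rank $r_j$ say. Multiplying $H^0(kL/2)$ by a section of $kL/2$ with multiplicity at least $k\rho/3$ shows that
\[
\sum_{j<k\rho/3}r_j\le(1-2^{-n}+o(1))\,h^0(kL).
\]
Langer's bound \cite[Theorem 3.3]{La} says that a torsion-free sheaf of rank $r$ with $\mu_{\max}\le tL^n$, $t\ge0$, has at most $rL^n\binom{t+\log(r+1)+n}{n}$ independent sections. With Lemma \ref{tensor} this gives, uniformly in $j$,
\[
h^0(\mathcal Q_j\otimes\ell kL)\le(1+o(1))\,r_j\,(\ell+1)^nk^nL^n/n!.
\]
Fix $\ell=\ell(n)$ with $(1+1/\ell)^n(1-2^{-n})<1$. Then vanishing to order $k\rho/3$ along the diagonal imposes fewer conditions on $H^0(\ell kL)\otimes H^0(kL)$ than its dimension. After averaging over $G$, we get an invariant effective $\Q$-divisor in the class $L\boxplus L$ with multiplicity at least $c\rho$ along the diagonal.

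Let $U=H^0(Z,kP)$, viewed on $X\times X$, and put $\nu=\dim U$. Multiplying $k/2$ times this divisor by $H^0(Z,kP/2)$ gives a subspace of dimension at least $2^{-2n-1}\nu$. So $U$ has a basis $s_1,\dots,s_\nu$ whose orders along the diagonal add up to at least $c\nu k\rho$.

Let $p$ be the sum of the orders of a basis adapted to the vanishing filtration at a general point of $X\times X$. Then $p\le\nu kw$. In local coordinates, a determinant $\det(\partial^{\alpha_i}s_j)$ vanishes identically if $\sum|\alpha_i|<p$, and some determinant with $\sum|\alpha_i|=p$ does not. The determinants of total order $p$ therefore transform as a tensor. They define a nonzero section $\mathcal W$ of $\Omega^{\otimes p}\otimes\nu kP$ on $(X\times X)_\reg$. Its order along the diagonal is at least $c\nu k\rho-p$.

Since $G$ is abelian, $1\times G$ acts on $U$, and so it acts on $\mathcal W$ by a character. Restrict $\mathcal W$ to $\{y\}\times X$ for very general $y$. A nonzero component of the restriction is a section of $\Omega_X^{\otimes i}\otimes\nu kL$ with $i\le p$. Its $|G|$-th tensor power descends to $V_\reg$, because $G$ acts freely in codimension one. Lemma \ref{tensor} on $V$ now gives
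\[
c\nu k\rho-p\le\nu k\,w(V,L)+np .
\]
Pulling divisors back by a projection $Z\to V$ shows that $w(V,L)\le w$. Hence $c\rho\le(n+2)w$.
\end{proof}

The next lemma applies the differentiation method of \cite{EKL} to the successive minima of \cite{AI}. A related volume estimate, also based on (B), appears in \cite{UI}.

\begin{lem}\label{gap}
Put $d=\dim Z$ and $w=w(Z,P)$. The pair $(Z,P)$ determines a fibration $Z\rat B$, with $e=\dim B>0$, whose very general fibre $F$ satisfies
\[
\kappa(F)=0,\qquad P^d\ge c\,w^e\,(P^{d-e}\cdot F).
\]
It is preserved by all automorphisms of $(Z,P)$, including semilinear ones.
\end{lem}

\begin{proof}
For very general $z$ and $0<t<w$, let $\Sigma_z(t)$ be the intersection of all effective $\Q$-divisors in the class $P$ with multiplicity at least $t$ at $z$. Its dimension $f(t)$ at $z$ is less than $d$ and is nondecreasing in $t$. Let $t$ be the largest of the numbers $2^{-i}w$, $2\le i\le d+1$, with $f(t)=f(2t)=f$. Let $F_0$ be an $f$-dimensional component of $\Sigma_z(t)$ through $z$. It is also a component of $\Sigma_z(2t)$.

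A section of $kP$ vanishing to order $2kt$ at $z$ moves in a family with $z$. Its derivatives in $z$ of order at most $kt$ still vanish to order $kt$, so they vanish on $F_0$. As the varieties $F_0$ cover $Z$, the section has order at least $kt$ along $F_0$ \cite[Proposition 2.3]{EKL}. Thus $\Sigma_y(t)\subset\Sigma_z(2t)$ for very general $y\in F_0$. Near $y$ the right side is $F_0$, and the left side has dimension $f$, so the two agree near $y$. Hence $F_0$ is unique, and the map $z\mapsto F_0$ to the Chow variety is a fibration with fibres $F_0$.

Choose a linear system in some $|kP|$ with multiplicity $2kt$ at $z$ and base locus $\Sigma_z(2t)$. Intersecting $d-f$ general members, and discarding at each stage the components which do not contain $F_0$, gives
\begin{equation}\label{bezout}
P^d\ge t^{d-f}\,(P^f\cdot F_0).
\end{equation}
If $f=0$ we are done. Otherwise, an average of many general members gives $\Theta\sim_\Q P$ such that $F_0$ is a log canonical centre of $(Z,\lambda\Theta)$ for some $0<\lambda\le d/t$. By adjunction \cite{FH}, on the normalization of $F_0$ the class $2\lambda P-K$ is represented by an effective divisor.

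We have $\kappa=\kappa(F_0)\ge0$, as $F_0$ is a general fibre. Let $H$ be the free moving part of $|mK|$ on a resolution of $F_0$, with $m$ as in (B). Then $2\lambda mP-H$ is pseudoeffective. So the Iitaka fibre $F$ of $F_0$ satisfies
\[
(2\lambda m)^\kappa\,(P^f\cdot F_0)\ge H^\kappa\cdot P^{f-\kappa}\ge P^{f-\kappa}\cdot F.
\]
By \eqref{bezout}, the relative Iitaka fibration has the required properties. The fibration involved no choices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
We show that the fibration of Lemma \ref{gap} comes from a product. Let $H$ be the Weil divisor on $Z$ obtained by pulling back a very ample divisor from $B$. On a resolution of the fibration, the canonical divisor is effective and contains every exceptional divisor, by Lemma \ref{terminal}. So a rational function with poles bounded by a multiple of $H$ restricts to a pluricanonical section on $F$, and is constant there. Hence the ratios of sections of multiples of $H$ generate exactly $\C(B)$.

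Since $q(X)=0$, the pull-back of $H$ to $X\times X$ is linearly equivalent to some $H_1\boxplus H_2$. Its field of section ratios is $\C(X_1\times X_2)$, where $X\rat X_i$ is the Iitaka fibration of $H_i$. This field is algebraically closed in $\C(X\times X)$, and its field of $G$-invariants is $\C(B)$. It is therefore the algebraic closure of $\C(B)$ in $\C(X\times X)$. So the fibrations $X\rat X_i$ are canonical and equivariant. Exchanging the factors shows that they coincide. Thus $d_1=\dim X_1=e/2$ is positive.

Let $F_1$ be a very general fibre of $X\rat X_1$. Relative pluricanonical sections, twisted by an ample divisor on $X_1$, give sections of multiples of $H_1$, because $K_X\sim0$. Their ratios are constant on $F_1$, so $\kappa(F_1)=0$.

Let $G_0$ be the kernel of the action on $X_1$. Put $v=L^{n-d_1}\cdot F_1$ and $\rho=w(X,L)$. The map $F_1\times F_1\rat F$ has degree $|G_0|$, so Lemmas \ref{wronskian} and \ref{gap} give
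\[
(L^n)^2/|G|\ge c\,\rho^{2d_1}v^2/|G_0|.
\]
On a resolution of $X\rat X_1$ the fibre has trivial normal bundle, and sections of $kL$ vanish along it to order at most $k\rho$. Filtering by this order gives $L^n\le C\rho^{d_1}v$. Hence $|G/G_0|\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
We will use terminal models which are equivariant and are defined over the field of definition of $Y$. To construct one, let $E\sim_\Q K_Y$ be effective and let $A$ be an invariant ample divisor. By (A) and \cite{BCHM} there is a terminal model with $K\sim_\Q0$ on which the transform of $A$ is semiample. The resulting contraction is small, because $A$ is ample on $Y$. Its image $X$ is thus terminal. The divisors contracted by $Y\rat X$ are the components of $E$. So $X=\mathrm{Proj}\bigoplus_jH^0(Y,j(A+\ell E))$ for large $\ell$, which is the model we need.

Let $G$ be the group in the theorem. The index one cover $\hat X\to X$ has bounded degree $r$ by (C), and $G$ lifts to a central extension $\hat G$ by $\mu_r$. Applying (C) to $\hat X/\hat G$ with its branch divisor bounds the character of $\hat G$ on the volume form. So a subgroup of bounded index preserves this form and acts by translations on $\Alb(\hat X)$. These translations are $\mu_r$-invariant and map to zero in $\Alb(X)$, so they are killed by $r$. Replacing $Y$ by a resolution of $\hat X$, we may assume that $G$ preserves a nonzero holomorphic $n$-form. We may also assume that $G$ is abelian. Indeed a maximal abelian normal subgroup of a Sylow subgroup is self-centralizing in it, so a bound on abelian subgroups bounds the whole group.

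Consider fibrations $Y\rat B$ with fibres $F$ of Kodaira dimension zero, such that $G$ acts trivially on $B$ and the Albanese map factors through $B$. The Albanese map is one \cite{Ka1,Ka2}. If $\dim F>0$, we will increase $\dim B$ after passing to a subgroup of bounded index. After at most $n$ steps $B$ is birational to $Y$ and the subgroup is trivial, which proves the theorem.

If $q(F)=0$, apply Proposition \ref{main} to the equivariant terminal model of the generic fibre, over $\overline{\C(B)}\cong\C$. The resulting fibration is Galois invariant, so it is defined over $\C(B)$ and gives the next step.

If $q(F)>0$, the next step is the relative Albanese map. A subgroup of bounded index acts on its fibres by translations. So we must bound the group of rational torsion points
\[
(\mathbb V\otimes\Q/\Z)^{\pi_1(B^0)},\qquad\mathbb V=H_1(F,\Z)/\text{torsion},
\]
where $B^0$ is a small Zariski open set in a smooth model of $B$. The map $H^1(Y)\to H^1(F)$ is zero, so $\mathbb V$ has no invariants, by semisimplicity and the invariant cycle theorem \cite{De}.

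Let $R$ be a very general fibre of the maximal rationally connected fibration $B\rat B_0$. Let $\mathbb U\subset\mathbb V$ be the invariants of $\pi_1(R\cap B^0)$, whose image in $\pi_1(B^0)$ is normal. There is a rational curve in $R$ whose open part surjects onto the profinite fundamental group of $R\cap B^0$ \cite{Ko3}. On this curve, $\mathbb V/\mathbb U$ is the lattice of an abelian variety with trivial trace. So (D) bounds the invariants of $(\mathbb V/\mathbb U)\otimes\Q/\Z$.

By (A), $\kappa(B_0)\ge0$ and the general fibre $Y'$ of $Y\rat B_0$ has a good minimal model. Kawamata's inequality $\kappa(Y)\ge\kappa(Y')+\mathrm{Var}$ \cite{Ka2} shows that this fibration is birationally isotrivial. Hence the monodromy on $H^1(Y',\Q)$ is finite. By the invariant cycle theorem for $Y'\rat R$, the monodromy on $\mathbb U$ is finite too, and so has bounded order. Since $\mathbb U$ has no invariants, this order kills the invariants of $\mathbb U\otimes\Q/\Z$. The two bounds together complete the step.
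\end{proof}

\section{Proof of Theorem \ref{thm2}}

We return to the notation of Section 2. For $D\le1$, apply Proposition \ref{skoda} to the metric $D^{-2}\omega$. This shows that Propositions \ref{skoda} and \ref{klt} hold with $a=a(n,1)/D^2$. Choose $D$ so small that $a\ge m(n)$, with $m=m(n)$ as in (B).

By Proposition \ref{klt}, a nonzero section of $mK_W$ has no zeros, so $b=0$. For small $D$ the group $\Gamma$ is virtually nilpotent \cite{KW}, hence residually finite. Thus $\Gamma=\Phi$, and the first assertion follows from Proposition \ref{fibre} and Theorem \ref{thm1}.

If $X$ is not uniruled, (A) and (B) give a nonzero section $\sigma$ of $mK_X$. The function $m^{-1}\log|\sigma|^2$ is $\omega$-plurisubharmonic, so $|\sigma|^{-2}$ is integrable by Proposition \ref{skoda}. Therefore $\sigma$ has no zeros and $mK_X$ is trivial. This proves Theorem \ref{thm2}.

\begin{rem}\label{last}\rm
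The subgroup $N$ in Theorem \ref{thm1} is trivial whenever $\pi_1(F)$ is residually finite. Campana's abelianity conjecture \cite{Ca} predicts that fundamental groups of manifolds of Kodaira dimension zero are virtually abelian; see \cite{FGSW} for recent work on Calabi-Yau spaces. Wherever that statement is available, Theorem \ref{thm1} holds for $\pi_1(X)$ itself. We have not used it.
\end{rem}

\end{document}
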